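# Critical exponents of the $O(N)$ sigma model in 3D at large finite $N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the critical point of the nearest-neighbour $O(N)$ sigma model on $\mathbb Z^3$, with $N$ large but fixed. We prove two-sided power laws for the susceptibility, the correlation length and the summed critical two-point function, with exponents $\gamma=2+O(1/N)$, $\nu=1+O(1/N)$ and $\eta=O(1/N)$. In particular the critical behaviour is not of mean-field type, and there is no long-range order at the critical point. The proof is an exact renormalization group analysis that follows the large $N$ saddle point through all scales and removes large fields by resampling.

## 1. Introduction

A principal use of the large $N$ method in physics is to compute critical exponents in three dimensions [St, Ma, Wi]. Its rigorous versions have mostly kept away from the critical point, or have sent $N$ to infinity before looking at long distances. Shen, Zhu and Zhu [SZZ], continuing [SSZZ], proved that the linear sigma model on the three-dimensional torus converges to a massive free field when the mass is large or the coupling is small. They list the full range of parameters, infinite volume and the phase transition as open directions. This paper treats the critical point itself, in infinite volume and at fixed $N$.

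We work with the lattice model at infinite coupling, where the spins $\Phi_x\in\mathbb R^N$ have fixed length. On $\Lambda=(\mathbb Z/L\mathbb Z)^3$, with $L$ a power of $2$, consider
$$\mu_{\beta,L}(d\Phi)\propto\exp\Big(-\frac N2\sum_{\text{edges }xy}|\Phi_x-\Phi_y|^2\Big)\prod_x\delta(|\Phi_x|^2-\beta)\,d\Phi_x .$$
This is the classical $N$-vector model at inverse temperature $N\beta$.

### 1.1. Main results

Let $S_{\beta,L}(x)=\mathbb E\,\Phi_0\cdot\Phi_x$, which is nonnegative by the first Griffiths inequality. Uniqueness of the infinite-volume limit is not known, so we define
$$\chi(\beta)=\limsup_L\sum_xS_{\beta,L}(x),\qquad \chi_R(\beta)=\limsup_L\sum_{|x|\le R}S_{\beta,L}(x),$$
$$\xi(\beta)^{-1}=\liminf_{|x|\to\infty}-|x|^{-1}\log\limsup_LS_{\beta,L}(x),\qquad \beta_c=\inf\{\beta:\chi(\beta)=\infty\}.$$
Let $\beta_*=(-\Delta_{\mathbb Z^3})^{-1}(0,0)$ be the critical point of the spherical model.

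**Theorem 1.1.** *There are $N_0,C,c>0$ such that the following holds for all $N\ge N_0$. We have $|\beta_c-\beta_*|\le C/N$, and $\xi(\beta)<\infty$ for every $\beta<\beta_c$. For $0<t\le c$,*
$$c\,t^{-2+C/N}\le\chi(\beta_c-t)\le C\,t^{-2-C/N},\qquad c\,t^{-1+C/N}\le\xi(\beta_c-t)\le C\,t^{-1-C/N}.$$

**Theorem 1.2.** *For $N\ge N_0$ and all $R\ge1$,*
$$c\,R^{2-C/N}\le\chi_R(\beta_c)\le C\,R^{2+C/N}.$$
*In particular no limit of the measures $\mu_{\beta_c,L}$ has long-range order.*

The mean-field values are $\gamma=1$ and $\nu=1/2$, so both fail. The order $1/N$ of our errors matches the predictions $\gamma\approx2-24/(\pi^2N)$ and $\eta\approx8/(3\pi^2N)$ of [Ma].

We now describe earlier work. Convergence to the spherical model goes back to Stanley [St] and Kac–Thompson [KT]. Kupiainen [Ku] obtained the $1/N$ expansion and a mass gap for fixed $\beta<\beta_*$. Shcherbina [Sh], Aru–Korzhenkova [AK] and Jiang–Hou–Li [JHL] obtained large $N$ limits of correlations and local laws; the estimates of [JHL] are uniform in the volume and include $\beta_*$. Delgadino–Smith [DS] treated the planar linear model in infinite volume. These results do not determine the critical exponents at fixed $N$.

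The closest work is by Gawędzki and Kupiainen [GK1, GK2]. They controlled the large $N$ fixed point in the hierarchical approximation, and proposed the extension to the full three-dimensional model. Non-classical exponents are also known for long-range $O(N)$ models just below their upper critical dimension [Sl]. For the three-dimensional Ising model, continuity of the transition is proved in [ADS], with tools unavailable for large $N$. We know of no earlier proof of Theorem 1.1 or 1.2.

### 1.2. Methodology and difficulties

We observe block spins through Gaussian noise and weaken the observation scale by scale. The effective potential then solves Polchinski's equation [Po, BBD]. At $N=\infty$ a solution is the free energy $\mathcal F$ of the spherical model with sources. We show that the true potential stays within $O(1/N)$ of $\mathcal F$ at all scales, after adjusting the temperature and the field normalization. There are three difficulties.

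First, the coupling is not small, and $\mathcal F$ must be controlled for all bounded sources, uniformly in the scale. We do this with a weighted monotonicity estimate and a spectral gap derived from the spherical constraint.

Second, large fields occur at every scale. As in Bałaban's large field operation [Ba], we remove them at the cost of an exponentially small correction. Here the operation is a Markov kernel acting independently on each cell, and its effect is controlled by Dobrushin's criterion. No cluster expansion is needed.

Third, the linearized flow must contract apart from two directions. We prove this first for energy densities, where the saddle point equation identifies the two directions. A two-norm inequality of Lasota–Yorke type [LY] then upgrades it to derivatives.

### 1.3. Background and heuristics

At $N=\infty$ the field is free, with a mass $M$ determined by $(-\Delta+M^2)^{-1}(0,0)=\beta$. In three dimensions this gives $M\asymp\beta_*-\beta$, hence $\nu=1$ and $\gamma=2$. At distance $R$ the corrections are powers of $N^{-1}\log R$. The exponents at fixed $N$ therefore concern distances beyond $e^N$, where the $1/N$ expansion is not uniform and events of probability $e^{-cN}$ are everywhere.

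### 1.4. Future directions

We bound the exponents but do not prove that they exist or that $\eta>0$. We do not treat $\beta>\beta_c$. The continuum linear model of [SZZ] would also require an analysis of the crossover from the Gaussian fixed point.

### 1.5. Structure of the paper

Section 2 studies $\mathcal F$. Section 3 constructs one renormalization step, and Section 4 proves the contraction. Section 5 proves the theorems. Appendix A lists standard tools.

### 1.6. Some notations

For dyadic $R$, *level $R$* refers to the torus $\mathbb T=R^{-1}\Lambda$, with mass $R^{-3}$ at each point, and to the field $R^{1/2}\Phi(R\,\cdot)$. We only use levels at which the side of $\mathbb T$ exceeds a large constant. We write $\Delta$ for the lattice Laplacian of $\mathbb T$, $\omega(p)$ for the symbol of $-\Delta$, $G_1=(1-\Delta)^{-1}$, and $H^s$ for the Sobolev spaces. The subscript $\mathrm{ul}$ denotes the supremum of norms localized by smooth cutoffs of unit size.

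The unit cubes of $\mathbb T$ are *blocks*, with indicators $b_x$, and the cubes of side $2$ are *cells*. We identify a vector $(u_x)$ with $\sum u_xb_x$, and a matrix $(K_{xy})$ with $\sum K_{xy}b_x\otimes b_y$. The projection onto cell-constant vectors is $\mathsf P$. Passing to level $2R$ multiplies an external field by $2^{5/2}$ and a mass operator by $4$.

Constants $C,c$ never depend on $N,L,R$. Parameters are fixed in the order $\ell,\kappa,q,\alpha,n,\bar\tau$, and then $N$ is taken large. Constants $C_0,c_0$ depend on $\ell$ only.

## 2. The saddle point and its uniform estimates

For $h:\mathbb T\to\mathbb R^N$, a symmetric operator $K$ and $\bar\beta=R\beta_*+\tau$, put
$$\mathcal F(h,K,\tau)=\min_{\sigma}\Big\{\tfrac12\langle h,H^{-1}h\rangle-\tfrac12\log\det H+\tfrac{\bar\beta}2\int\sigma\Big\},\qquad H=-\Delta+K+\sigma. \tag{2.1}$$
The minimum is over functions $\sigma$ with $H>0$, and the expression is strictly convex and coercive. At the minimizer let $G=H^{-1}$, $m=Gh$ and $Q(x,y)=G(x,y)+m(x)\cdot m(y)$. Then
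$$Q(x,x)=\bar\beta,\qquad\nabla_h\mathcal F=m,\qquad D_K\mathcal F[A]=-\tfrac12\operatorname{tr}AQ,\qquad\partial_\tau\mathcal F=\tfrac12\int\sigma. \tag{2.2}$$
A change of level doubles $\tau$ and changes $\mathcal F$ only by a constant. We also use
$$\mathcal D\mathcal F=\partial_z\mathcal F(zh,z^2K,\tau)|_{z=1}=\langle h,m\rangle-\operatorname{tr}KQ.$$

Data are *admissible* if they are of one of two types.

- **(I)** $R\ge2$, $|h|\le\ell^{-5/2}$ and $-\tau_*\le\tau\le c_0\kappa$. The operator $K$ is nonnegative, its kernel has values in $[0,2\kappa]$ and vanishes for $|x-y|>4$, and $\int K(x,y)|x-y|\,dy\ge\kappa/10$.
- **(II)** $R=1$, $|h|\le\kappa^{-1/2}$ and $1/10\le\bar\beta\le\beta_*+c_0\kappa$. For some $t\in[0,1]$, $-\Delta+K=-t\Delta+\frac{t\kappa}4\mathsf P$ up to a constant.

Class (I) is convex and translation invariant.

**Proposition 2.1.** *For $\ell$ large, $\tau_*=c/\ell$ and $\kappa$ small, data of type (I) satisfy*
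$$\|m\|_{H^1_{\rm ul}}+\|\sigma\|_{H^{-1/2}_{\rm ul}}\le C_0,\qquad c_0(\kappa+\tau^-)^2(1-\Delta)\le H\le C_0(1-\Delta),$$
*where $\tau^-=\max(-\tau,0)$. For type (II), $|m|\le1$, and the same holds with $C_0(1+\|h\|_\infty)$ in place of $C_0$.*

*Proof.* Constants $C,c$ in this proof are absolute.

**Step 1** (Weighted estimate). Put $H_*=-\Delta+\ell^{-2}+K$, $G_*=H_*^{-1}$, $U=\sigma-\ell^{-2}$ and $\|f\|_*^2=\langle f,H_*f\rangle$. Fix $x_0$ and small $\vartheta,\delta$, with $\delta\ell\ge10$, and let
$$w=d^{-\vartheta}e^{-\vartheta d/\ell},\qquad d(x)=\max(|x-x_0|,\delta\ell).$$
We have $|\nabla\log w|\le C\vartheta(d^{-1}+\ell^{-1})$. For $\kappa\le\vartheta\ell^{-2}$, Hardy's inequality $\|f/d\|\le C\|f\|_*$ therefore gives
$$w^{\pm1}H_*w^{\mp1}=H_*^{1/2}(1+O(\vartheta))H_*^{1/2},$$
uniformly in $\delta$. Fix $\vartheta$ so that the symmetric parts of $wH_*w^{-1}$ and $w^{-1}G_*w$ are at least $H_*/2$ and $G_*/2$.

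Let $\theta(x)=G_*(x,x)-\bar\beta$. For $K=0$ and $\tau=0$ this is a negative constant of order $1/\ell$. By the Neumann series, $K$ changes $G_*$ by $G_\ell\tilde KG_\ell$, where $G_\ell=(\ell^{-2}-\Delta)^{-1}$ and $\tilde K$ has kernel $O(\kappa)$. The kernel of $G_\ell$ has integral $\ell^2$, and its gradient has $L^1$ norm $O(\ell)$. So for $\kappa\le c\ell^{-5}$ we have $-\theta\asymp1/\ell$ and $|\nabla\theta|\le\ell^{-2}$.

By (2.2), the diagonal of $G_*-G=GUG_*$ is $\theta+|m|^2$. Hence
$$\int w^2U(\theta+|m|^2)=\operatorname{tr}\big(wUGUw\cdot w^{-1}G_*w\big)\ge\tfrac12\|G^{1/2}wUG_*^{1/2}\|_{\rm HS}^2.$$
Since $H>0$ means $-U\le H_*$, we have $\int w^2U\theta\le\|w|\theta|^{1/2}\|_*^2\le C\ell^{-2\vartheta}$. Also
$$\int w^2U|m|^2=\langle w^2m,h-H_*m\rangle\le-\tfrac14\|wm\|_*^2+C\ell^2\|wh\|^2.$$
Together these give
$$\|G^{1/2}wUG_*^{1/2}\|^2_{\rm HS}+\|wm\|_*^2\le C\ell^{-2\vartheta}. \tag{2.3}$$

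**Step 2** (Form bound). On the ball $B(x_0,\delta\ell)$ the weight is a constant of order $(\delta\ell)^{-\vartheta}$. For $f$ supported there, (2.3) gives
$$|\langle f,Uf\rangle|\le C\delta^\vartheta\|f\|_*\big(\|f\|_*^2+|\langle f,Uf\rangle|\big)^{1/2}.$$
Fix $\delta$ so that this implies $|\langle f,Uf\rangle|\le\frac14\|f\|_*^2$. A quadratic partition of unity at scale $\delta\ell$ then yields
$$\pm\sigma\le\tfrac12(-\Delta)+C\ell^{-2}. \tag{2.4}$$
This proves the upper bound on $H$. With (2.3) and (A.1) it gives the bounds on $m$ and $\sigma$.

**Step 3** (Gap). Let $H\psi=\mu\psi$ be the lowest eigenpair, with $\|\psi\|=1$. We may assume $\mu\le\ell^{-2}$, and then $\|\nabla\psi\|^2\le C\ell^{-2}$ by (2.4). Let $g=(s^2-\Delta)^{-1}\delta_0$ with $s\le1$, and $D(y)=\|g-g(\cdot-y)\|^2$. Then
$$g(0)\ge R\beta_*-Cs,\qquad\|\nabla g\|^2\le g(0),\qquad\|g\|^2\le C/s,\qquad D(y)\asymp|y|\quad(|y|\le4).$$
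Every function $f$ satisfies $f(x)^2\le G(x,x)\langle f,Hf\rangle\le\bar\beta\langle f,Hf\rangle$. We apply this to $f=\psi\,g(\cdot-x)$ and integrate over $x$. The eigenvalue equation gives
$$\frac{g(0)^2}{\bar\beta}\le\mu\|g\|^2+\|\nabla g\|^2\Big(1-\frac{\|\nabla\psi\|^2}{6R^2}\Big)-\frac12\iint K(y,z)\psi(y)\psi(z)D(y-z). \tag{2.5}$$
Write $2\psi(y)\psi(z)=\psi(y)^2+\psi(z)^2-(\psi(y)-\psi(z))^2$. The double integral is then at least $c\kappa-C\kappa\|\nabla\psi\|^2$, which is at least $c\kappa/2$ for $\ell$ large. Since $g(0)^2/\bar\beta-g(0)\ge g(0)-\bar\beta$, we obtain
$$C\mu/s\ge c\kappa-\tau-Cs.$$
Taking $s$ to be a small multiple of $\kappa+\tau^-$ gives $\mu\ge c(\kappa+\tau^-)^2$. With (2.4) this is the lower bound on $H$.

**Step 4** (Type (II)). Here $|Q(x,y)|\le\bar\beta$, and the diagonal of $HQ=1+h\otimes m$ bounds $H_{xx}$. In (2.5) the last two terms acquire a factor $t$. As $R=1$, the term $\|\nabla g\|^2\|\nabla\psi\|^2/6$ absorbs $C\kappa\|\nabla\psi\|^2$. So $C\mu/s\ge c(1-t)+ct\kappa-\tau-Cs$, and we conclude as before. ∎

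The linearization of the constraint involves the operator
$$\mathcal B\rho=\operatorname{diag}(G\rho G)+2m\cdot G(\rho m).$$
Differentiating (2.2) in $h$ gives $D\sigma[v]=2\mathcal B^{-1}(m\cdot Gv)$ and $Dm[v]=Gv-G(D\sigma[v]m)$. Taking the trace over the $N$ components,
$$\frac1N\operatorname{tr}\nabla_x\nabla_y\mathcal F=\langle b_x,Gb_y\rangle-\frac2N\mathsf s_{xy},\qquad\mathsf s_{xy}=\sum_{i=1}^N\langle m_iGb_x,\mathcal B^{-1}(m_iGb_y)\rangle. \tag{2.6}$$

We measure variations of $h$ in $H^{-1}$, and variations of $\bar\beta$, which may depend on $x$, in $H^{1/2}$. A variation $A$ of $K$ with bounded support is measured by the trace norm of $G_1^{1/2}AG_1^{1/2}$. Quasi-locality is defined in Appendix A.2.

**Lemma 2.2.** *For admissible data, $\langle b_x,Gb_y\rangle$ and $\mathsf s_{xy}$ are quasi-local. So are all their derivatives, and all derivatives of $\sigma\in H^{-1/2}$ and $m\in H^1$. The constants depend only on the order of the derivative and on the bounds in Proposition 2.1. Moreover, for a cutoff $\zeta_z$ at $z$ and the basis $(\mathsf e_i)$ of $\mathbb R^N$,*
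$$\sum_i\|\zeta_zD\sigma[b_x\mathsf e_i]\|^2_{H^{-1/2}}\le Ce^{-c|x-z|}.$$

*Proof.* The operator $H:H^1\to H^{-1}$ has finite range and is coercive, so $G$ is quasi-local. By (A.1), the form $\int\rho fg$ is local and bounded on $H^{-1/2}\times H^1\times H^1$. A trace of alternating factors $G$ and variations of $H$, with at least two variations, is quasi-local: estimate two of the variations in Hilbert–Schmidt norm. Thus $\mathcal B:H^{-1/2}\to H^{1/2}$ is quasi-local. It is coercive, because
$$\langle\rho,\mathcal B\rho\rangle\ge\|G^{1/2}\rho G^{1/2}\|_{\rm HS}^2\ge c\|\rho\|^2_{H^{-1/2}}.$$
Hence $\mathcal B^{-1}$ is quasi-local.

Repeated differentiation of (2.2) expresses each derivative as a finite sum of contractions of these objects, $m$ and the variations. Component indices occur only in scalar products, and $\sum_i\|m_if\|_{H^{1/2}}^2\le C\|m\|^2_{H^1_{\rm ul}}\|f\|^2_{H^1}$. So no bound depends on $N$. ∎

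Write $T_y$ for translation, $\partial_y=T_y-1$ and $\partial_y^2=\partial_y+\partial_{-y}$. On operators these act by conjugation, and we then write $\delta_y$ and $\delta_y^2$.

**Lemma 2.3.** *Consider data of type (I) with $K=\kappa I$ and $h$ constant on blocks. Let $\sigma',m'$ be derivatives in a block-constant direction $v$ with $\|v\|_\infty\le1$.*

*(a) $\sigma,\sigma'$ are bounded in $L^3_{\rm ul}$, $m,m'$ are bounded in $H^2_{\rm ul}$, and $G:H^{s-2}\to H^s$ is bounded for $0\le s\le2$.*

*(b) $\|\partial_y\sigma\|_{H^{-1/2}_{\rm ul}}+\|\partial_ym\|_{H^1_{\rm ul}}\le C|y|$, and $\|\partial_y^2\sigma\|_{H^{-1/2}}\le C|y|^{7/4}|\mathbb T|^{1/2}$.*

*Proof.* Translating the data changes them by $O(|y|)$ per block, in the norms of Lemma 2.2. That lemma gives the first bound in (b), and the same bound for $\partial_y\sigma'$. Taking $|y|=1/R$ shows that $\sigma,\sigma'$ are bounded in $H^{1/2}_{\rm ul}\subset L^3_{\rm ul}$. They therefore multiply $H^1$ into $L^2$. The rest of (a) follows from $Hm=h$, $Hm'=v-\sigma'm$, duality and interpolation.

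Put $\rho=\partial_y^2\sigma$. The constraint gives $\operatorname{tr}(\rho\,\delta_y^2Q)=0$. Expand with the resolvent identity. In each product of two first differences, estimate one factor in the uniformly local norm and the other globally. This gives
$$\langle\rho,\mathcal B\rho\rangle=2\langle G\rho m,\partial_y^2h-(\delta_y^2K)m\rangle-\operatorname{tr}(G\rho G\,\delta_y^2K)+O\big(|y|^2\|\rho\|_{H^{-1/2}}|\mathbb T|^{1/2}\big).$$
By (a), multiplication by $m$ preserves $H^{\pm1/2}$. So by (a) and (A.1), $\|G\rho m\|_{H^{3/2}}$ and the Hilbert–Schmidt norm of $G\rho G:L^2\to H^{3/2}$ are at most $C\|\rho\|_{H^{-1/2}}$.

Step functions lie in $H^{1/4}$, and $\partial_y^2:H^{1/4}\to H^{-3/2}$ has norm $O(|y|^{7/4})$. Also
$$\delta_y^2K=\partial_y^2K+K\partial_y^2+\sum_\pm\partial_{\pm y}K\partial_{\pm y}^*,$$
where $K:L^2\to H^{1/4}$ is bounded, with Hilbert–Schmidt norm $O(|\mathbb T|^{1/2})$. The right side of the previous display is therefore $O(|y|^{7/4}\|\rho\|_{H^{-1/2}}|\mathbb T|^{1/2})$. Coercivity of $\mathcal B$ finishes the proof. ∎

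## 3. Decomposition into Markov steps

### 3.1. Variables and norms

At each level we use variables $u_x\in\mathbb R^N$ indexed by blocks, and write $u_B$ for those in the cell $B$. Let $\Gamma_K$ be the Gaussian law with covariance $K/N$ in each component. For $t\in[0,1]$ put
$$K_t=\kappa\big((1-t)I+\tfrac t4\mathsf P\big),\qquad\mathcal F_t(u)=\mathcal F(u,K_t,\tau).$$
The law $\Gamma_{K_1}$ lives on cell-constant vectors, and becomes $\Gamma_{K_0}$ at the next level.

At level $1$ we add a variable for each edge $xy$, forming a cell by itself. Its entry in $K_t$ is $\kappa(1-t)$, and its test function is $\kappa^{-1/2}(b_x+b_y)$. The edges contribute $(1-t)(12+\Delta)$ to the operator $K_t$, so the data are of type (II). At $t=1$ the edge variables vanish.

Let $a=\frac12\ell^{-5/2}$ and $\mathbb B(r)=\{u:|u_B|\le r\text{ for all }B\}$. For a function $f$, let $|f|_{x_1\dots x_l}$ be the supremum over its domain of the norm of the multilinear form $\nabla_{x_1}\cdots\nabla_{x_l}f$. We call these numbers *entries*, and set
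$$\|f\|_{k,\alpha}=\sum_{l=1}^k\sup_{x_1}\sum_{x_2,\dots,x_l}e^{\alpha\operatorname{diam}(x_1,\dots,x_l)}|f|_{x_1\dots x_l}.$$
Additive constants are ignored. Derivatives of maps are measured in the same way, with any one index held fixed. Such bounds are preserved by the chain rule.

Functions may also depend linearly on a spectator field $j$ with $|j_x|\le1$. It is rescaled like $u$, is otherwise never changed, and counts as a variable in the norms. This encodes a family $(O_x)$ as $j\cdot O$. All our functions are invariant under $O(N)$ and under the lattice symmetries preserving the cells.

By Lemma 2.2 there is $\alpha_0>0$ with $\|\mathcal F_t\|_{2,\alpha_0}\le C$ on $\mathbb B(a)$. For small $\alpha$, the functions $\mathcal F_t$, $\partial_\tau\mathcal F_t$ and $\mathcal D\mathcal F_t$ are bounded in $\|\cdot\|_{30,4\alpha}$. Also $|\mathcal F_t|_x\le C_0\kappa^{-1/2}$. Put
$$\mathcal H_A(f)=\frac1{2N}\operatorname{tr}(A\nabla^2f)+\frac12\langle\nabla f,A\nabla f\rangle.$$
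By (2.2) and (2.6), with $A=-\dot K_t$,
$$\partial_t\mathcal F_t=\mathcal H_A(\mathcal F_t)+\frac1N\sum_{x,y}A_{xy}\mathsf s_{xy}. \tag{3.1}$$

A function on the whole space is *tame* if $|f|_x\le C_0\kappa^{-1/2}$, $\|f\|_{2,\alpha}\le C$, and its entries of each order $l$ are $O(N^l)$.

Given $\Phi$, define the initial variables at level $1$ by $u_x=\kappa\Phi_x$ on sites and $u_{xy}=\kappa^{1/2}(\Phi_x+\Phi_y)$ on edges, plus independent noise of law $\Gamma_{K_0}$. We have $|\Phi_x+\Phi_y|^2+|\Phi_x-\Phi_y|^2=4\beta$, so the spins are independent given $u$. The law of $u$ is proportional to $e^{Nf^{\rm in}}\Gamma_{K_0}$, where $f^{\rm in}=\sum_xF(|h_x|^2)$ and $e^{NF(|h|^2)}$ is the spherical average of $e^{Nh\cdot\Phi}$. Moreover $\mathbb E[\Phi_x|u]=\nabla_xf^{\rm in}$.

**Lemma 3.1.** *The functions $f^{\rm in}$, $\partial_\beta f^{\rm in}$ and $j\cdot\nabla f^{\rm in}$ are tame. On $\mathbb B(a)$ they equal $\mathcal F_0$, $\partial_\tau\mathcal F_0$ and $j\cdot\nabla\mathcal F_0$, up to $O(1/N)$ in every norm $\|\cdot\|_{k,\alpha}$.*

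*Proof.* The product formula for Bessel functions gives $F'(y)=N^{-1}\sum_i(y+y_i)^{-1}$. Here $y_i\ge c$, because the positive zeros of $J_{N/2-1}$ exceed $N/2-1$. Hence $|F^{(l+1)}(y)|\le C_lF'(y)(1+y)^{-l}$. The Helmholtz equation for $e^{NF}$ reads
$$2F'+4yF'^2+\tfrac4NyF''=\beta.$$
In particular $F'\le C(1+y)^{-1/2}$. The one-site version of (2.1) solves the same equation without the $1/N$ term. Solving the quadratic gives the approximation on bounded sets. The dependence on $\beta$ is by scaling. ∎

### 3.2. Two Markov kernels

The first kernel is Gaussian. Let $K=K'+A$, with $A\ge c$ acting within cells. Under $\Gamma_K$ write $u=u'+\zeta$, with independent summands of laws $\Gamma_{K'}$ and $\Gamma_A$. The resulting kernel $u\mapsto u'$ maps $e^{Ng}\Gamma_K$ to $e^{Ng_1}\Gamma_{K'}$, where
$$g_s(u)=\frac1N\log\int e^{Ng(u+\zeta)}\Gamma_{sA}(d\zeta),\qquad\partial_sg_s=\mathcal H_A(g_s).$$
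The conditional law of $u$ given $u'$ is the law of $X_1$ for the Föllmer process (see [BBD])
$$dX_s=A\nabla g_{1-s}(X_s)\,ds+(A/N)^{1/2}dW_s,\qquad X_0=u'.$$

**Lemma 3.2.** *Suppose $\|g\|_{k,\alpha}\le C$, and $\|A\|\,\|g\|_{2,\alpha}$ is below a small absolute constant.*

*(a) We have $|g_s|_x\le|g|_x$ and $\|g_s\|_{k,\alpha}\le C$. The derivatives of $X$ in $u'$ up to order $k-1$ have deterministic bounds. If $g^*$ is another such function with $\|g^*\|_{k+1,\alpha}\le C$, then $X-X^*$ and these derivatives of it are $O(\|g-g^*\|_{k,\alpha})$.*

*(b) Under the law of $X_1$,*
$$|\operatorname{Cov}(\varphi,\psi)|\le\frac CN\sum_{x,y}e^{-\alpha|x-y|}\|\nabla_x\varphi\|_{L^2}\|\nabla_y\psi\|_{L^2}.$$

*(c) If $\|\varphi\|_{1,\alpha}\le1$, the entries of any order $l$ of $g_1$ and of $\mathbb E\varphi(X_1)$ are $O(N^{l/2})$.*

*Proof.* The gradient of $g_{1-s}$ is a martingale along $X$. So $\nabla g_s=\mathbb E\nabla g(X^{(s)})$, where $X^{(s)}$ is the process run for the last $s$ units of time. This gives $|g_s|_x\le|g|_x$.

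The noise is additive, so the Jacobian solves a pathwise linear equation. Its norm is at most $\exp(C\|A\|\sup_s\|g_s\|_{2,\alpha})$. By continuity in $s$, the smallness assumption gives $\|g_s\|_{2,\alpha}\le2\|g\|_{2,\alpha}$. At each higher order, the formula for $\nabla g_s$ and the equation for $X$ are linear in the top derivatives. Gronwall's lemma gives the remaining bounds, and also the bound on differences.

Part (b) is Itô's isometry combined with the Jacobian bound. For (c), a derivative in $u'$ in direction $v$ inserts the linear functional $N\langle A^{-1}v,X_1\rangle$ into a cumulant. By the same martingale representation, this functional has centred $L^p$ norms $O(N^{1/2})$. For cumulants containing $\varphi$ we use (b). ∎

The second kernel removes large fields. Fix $r\in[a/2,a]$ and a margin $\varrho\le r/2$. Choose a diffeomorphism $\pi:[0,\infty)\to[0,r)$ that is the identity on $[0,r-\varrho]$. We require that $\pi'\le1$, that $|\pi''|\le C/\varrho$ with an absolute constant, and that $\log\pi'$ has bounded derivatives. Let $\Pi$ act radially by $\pi$ in every cell. For $f$ defined on $\mathbb B(r)$ put
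$$\tilde f=f\circ\Pi+\frac1N\sum_B\log\pi'(|u_B|).$$

Let $\Gamma$ be the factor of $\Gamma_{K_t}$, $t<1$, belonging to one cell. Its polar density decreases along rays for $|u_B|\ge a/4$, since $\kappa\ll a^2$. Therefore $\Pi$ maps $\pi'\Gamma$ to $\mathsf a\Gamma$, where $0\le\mathsf a\le1$, and $\mathsf a=1$ for $|u_B|\le r-\varrho$.

The kernel acts on each cell independently. It keeps $u_B$ with probability $\mathsf a(u_B)$, and otherwise resamples it from $\mathsf a\Gamma/\Gamma(\mathsf a)$. It then applies $\Pi^{-1}$. This maps $e^{Nf}\Gamma_{K_t}$ to $e^{N\widetilde{\mathcal Cf}}\Gamma_{K_t}$, where on $\mathbb B(r)$
$$\mathcal Cf(u)=\frac1N\log\int e^{Nf(y)}\prod_B(\delta_{u_B}+\lambda_B)(dy_B),\qquad\lambda_B=\frac{(1-\mathsf a)\Gamma}{\Gamma(\mathsf a)}. \tag{3.2}$$
The normalized integrand is the conditional law of the old variable, given that the new one has image $u$ under $\Pi$.

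**Lemma 3.3.** *If $f$ and $\varphi$ are tame, then for every $k$ and $\alpha'<\alpha$,*
$$\|\mathcal Cf-f\|_{k,\alpha'}+\|D\mathcal C(f)\varphi-\varphi\|_{k,\alpha'}\le e^{-cN}\quad\text{on }\mathbb B(r).$$
*If $j\cdot O$ is tame, the conditional covariance of $O_x$ and $O_y$ is at most $e^{-cN}e^{-\alpha|x-y|}$.*

*Proof.* Put $f_s=f+s\varphi$ for $|s|\le1$, and $F=\mathcal Cf_s$. Mark the cells drawn from $\lambda_B$. This measure lives on $|y_B|\ge a/4$, where its Gaussian tail beats the factor $\exp(C_0N\kappa^{-1/2}|y_B|)$. So, conditionally on all other cells,
$$\mathbb E[1_{B\text{ marked}}(1+|y_B|)^p]\le C_pe^{-cN}.$$
Give two different states of a cell the distance $1+|y_B|+|y_B'|$. Differentiating the one-cell law in $y_{B'}$ bounds its Dobrushin coefficient by $e^{-cN}|f_s|_{BB'}$. Thus (A.4) applies, and proves the last assertion.

We have $\nabla_xF=\mathbb E[1_{x\text{ unmarked}}\nabla_xf_s(y)]$. This has three consequences.

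1. The first-order entries of $F-f_s$ are at most $e^{-cN}$.
2. By (A.4), $|F|_{xx'}\le CNe^{-\alpha|x-x'|}$.
3. Every derivative of $\nabla_xF$ in $(u,s)$ is bounded by a power of $N$.

To see the third, note that these derivatives are sums of powers of $N$ times joint cumulants. The observables involved are derivatives of $f_s$ and $\varphi$, and $\varphi$ itself. Up to a constant, $\varphi$ is the sum over $B$ of $\int_0^1y_B\cdot\nabla_B\varphi(ty)\,dt$. By tameness and (A.3), each observable is within $N^Ce^{-cd}$ in $L^p$ of a function of the cells at distance at most $d$ from its location. Split the locations into two distant groups and apply (A.4) to truncations of these functions. The cumulants are then at most $N^Ce^{-c\operatorname{diam}}$, so the sums over $B$ converge.

Now apply (A.3) in $(u,s)$, with a very high top order. By 1 and 3, every entry of $F-f_s$ and of $\partial_s(F-f_s)$ is at most $e^{-cN}$. By 2, applied to the two indices realizing the diameter, and 3, it is also at most $N^Ce^{-\alpha''\operatorname{diam}}$ for any $\alpha''<\alpha$. A weighted geometric mean of the two bounds proves the lemma. ∎

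### 3.3. One step

We divide each level into $q$ steps. At time $t=i/q$ we use the radius $r_i=a(1-i/4q)$ and the margin $\varrho=a/16q$. The *state* is a function $f$ on $\mathbb B(r_i)$, and the current variable has law proportional to $e^{N\tilde f}\Gamma_{K_t}$.

One step applies the Gaussian kernel with $A=-\dot K_t/q$, and then the second kernel with radius $r_{i+1}$. At $t=1$ we change level between the two kernels and return to radius $a$. This is possible because the new ball $\mathbb B(a)$ corresponds to a subset of the old $\mathbb B(a/2)$.

Call the resulting map on states $\Psi$. Its derivative $D\Psi(f)$ is the conditional expectation given the new variable. The kernels do not depend on $\beta$.

The smallness condition of Lemma 3.2 holds for $\tilde{\mathcal F}_t$, because
$$\|A\|\,\|\tilde{\mathcal F}_t\|_{2,\alpha_0}\le\frac{C_0\kappa}q\Big(C+\frac{\kappa^{-1/2}}{\varrho}\Big)$$
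with $C$ independent of $q$. We first choose $\kappa$ small and then $q$ large. Let $Y$ be the Föllmer process of $g^*=\tilde{\mathcal F}_t$, and put $\mathcal P\varphi=\mathbb E\varphi(\Pi Y_1)$.

We write $\|\cdot\|_k$ for the norm with rate $\alpha(1-i/4q)$ at time $i/q$. Each step may thus lose a little in the rate. A change of level doubles the rate, and we return to $\alpha$.

**Proposition 3.4.** *Let $t'=t+1/q$ and $f=\mathcal F_t+e$, with $\|e\|_{17}\le N^{-9/10}$.*

*(a) $\|\Psi(f)-\mathcal F_{t'}-\mathcal Pe\|_{17}\le C/N$.*

*(b) $\|D\Psi(f)\varphi-\mathcal P\varphi\|_k\le CN^{-1/4}\|\varphi\|_k$ for $k=16,17$.*

*(c) If $\varphi_t$ is $\partial_\tau\mathcal F_t$, $\mathcal D\mathcal F_t$ or $j\cdot\nabla\mathcal F_t$, then*
$$\|\mathcal P\varphi_t-\varphi_{t'}\|_{17}\le C/N,\qquad\|D\Psi(f)\varphi_t-\varphi_{t'}\|_{16}\le C(N^{-1}+\|e\|_{17}).$$

*Proof.* The output of the Gaussian kernel is tame by Lemma 3.2. By Lemma 3.3 we may therefore ignore the second kernel.

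**Step 1** (Confinement). Consider a process with the noise of $Y$ and drift $Av$, where $|v_x|\le C_0\kappa^{-1/2}$. Start it in $\mathbb B(r)$ with $r\in[a/2,a]$. The drift moves a cell by at most $C_0\kappa^{1/2}/q$. The noise is nearly orthogonal to the starting point, and increases $|u_B|^2$ by at most $C_0\kappa/q$, except with exponentially small probability. Since $\kappa$ is small, the excess of $|u_B|$ over $r+\varrho$ has exponentially small moments.

We use this as follows. Suppose $\|d\|_{k+1}\le C$ on the whole space and $\|d\|_k\le C/N$ on $\mathbb B(r+\varrho)$. Compare the process with its projection onto that ball. This shows that the derivatives of $d$ up to order $k$, evaluated along the process, are $O(1/N)$ in $L^p$, with the same weighted sums.

**Step 2** (The reference solution). Put $\bar g_s=\tilde{\mathcal F}_{t+s/q}$, with $\Pi$ fixed, and $w_s=g_s^*-\bar g_s$. Then $w_0=0$ and
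$$\partial_sw=\frac1{2N}\operatorname{tr}A\nabla^2w+\frac12\langle\nabla(g_s^*+\bar g_s),A\nabla w\rangle+d_s,\qquad d_s=\mathcal H_A(\bar g_s)-\partial_s\bar g_s.$$
The source has bounded norms everywhere. By (3.1) it is $O(1/N)$ on $\mathbb B(r_i-\varrho)$. Represent $w$ by the associated diffusion, whose derivatives are bounded as in Lemma 3.2. Step 1 gives
$$\|w_s\|_{20}\le C/N\quad\text{on }\mathbb B(r_i-2\varrho). \tag{3.3}$$
This is (a) for $e=0$.

Differentiating (3.1) in $\tau$, in the scaling $z$, or in a shift of $u$ shows that each $\varphi_t$ in (c) solves the linearized equation up to $O(1/N)$. The same argument, together with (3.3), proves the first bound in (c).

**Step 3** (Linearization). Let $X$ be the process of $\tilde f$. Lemma 3.2(a) gives
$$\|\mathbb E\varphi(\Pi X_1)-\mathcal P\varphi\|_{k-1}\le C\|e\|_k\|\varphi\|_k.$$
This proves the second bound in (c).

To recover the last derivative, normalize $\|\varphi\|_k=1$. Given an entry of order $k$, drop a $u$-index other than two indices realizing the diameter. Interpolate by (A.3) between the resulting entry of order $k-1$ and the bound of Lemma 3.2(c) at order $l$. With $\theta=1/(l-k+1)$, and $\alpha$ denoting the current rate, the entry is at most
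$$C\big(N^{-9/10}e^{-\alpha\operatorname{diam}}\big)^{1-\theta}N^{\theta l/2}.$$
For large $l$ this proves (b). Finally, integrate (b) along $\mathcal F_t+se$ with $\varphi=e$. The error is $O(N^{-1/4-9/10})$, which proves (a). ∎

## 4. Uniform estimates for the linearized flow

Let $\mathcal T_n$ be the product of the operators $\mathcal P$ over $n$ levels, from level $r\ge2$ to level $R=Mr$, where $M=2^n$. We put $\epsilon=1/M$. In this section $\mathcal F$ stands for $\mathcal F_0$ at the relevant level.

**Proposition 4.1.** *There are linear functionals $c_1,c_2,c_3$, independent of $n$ and bounded by $C\|\cdot\|_{16}$, with the following property. For every $\delta>0$ there are arbitrarily large $n$ such that, for $N$ large, $|\tau|$ small and $k=16,17$,*
$$\|\mathcal T_ne-Mc_1(e)\,\partial_\tau\mathcal F-c_2(e)\,\mathcal D\mathcal F\|_k\le\delta\|e\|_k,$$
$$\|\mathcal T_n(j\cdot o)-c_3(o)\,j\cdot\nabla\mathcal F\|_k\le\delta\|j\cdot o\|_k.$$
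*The choices are uniform in $r$ and $L$.*

Below, $o(1)$ tends to zero as $N\to\infty$ and $\tau\to0$ with $n$ fixed. Constants $C$ do not depend on $n$.

### 4.1. The Gaussian approximation

Composing the processes $Y$ gives $\mathcal T_n\varphi(u)=\mathbb E\varphi(\Pi\mathbf X(u))$. We use the units of level $R$ and follow the composition in time $s\in[0,n]$. The covariance $K_s$ then increases from $K=\kappa I$ to $\kappa\mathsf B^*\mathsf B$. Here $(\mathsf Bf)_x=\epsilon^{-5/2}\int_xf$, with the integral over the fine block $x$, of side $\epsilon$.

Freeze the saddle point $\sigma$ of the data $(u,K,\tau)$, and put $G_s=(-\Delta+K_s+\sigma)^{-1}$. Let
$$dh_s=\dot K_sG_sh_s\,ds+(\dot K_s/N)^{1/2}dW_s,\qquad h_0=u,$$
and let $\mathbf X^0$ be $h_n$ read at level $r$. This is the Föllmer process of a quadratic function. Let $\mathsf P_M$ be the projection onto vectors constant on coarse blocks, and $\mathsf A=\kappa(1-\epsilon^2\mathsf P_M)$. Then $\mathbf X^0$ is Gaussian, with mean $\mu$ and covariance $\Sigma/N$ given by
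$$\mu=\epsilon^{5/2}u+\mathsf A\mathsf Bm,\qquad\Sigma=\mathsf A+\mathsf A\mathsf BG\mathsf B^*\mathsf A. \tag{4.1}$$

**Lemma 4.2.** *Uniformly in $u\in\mathbb B(a)$, in the sites $x,y$ and in unit vectors $v$,*
$$\|\mathbf X_y-\mathbf X_y^0\|_{L^2}=o(1),\qquad\|\nabla_x\mathbf X_y[v]\|_{L^{17}}\le C\epsilon^{1/2}+o(1).$$

*Proof.* Differentiate (3.1) with respect to the function $\bar\beta(\cdot)$. This shows that the saddle point $\sigma_t(u)$ solves the linearized equation, up to $O(1/N)$ in $H^{-1/2}_{\rm ul}$. Apply Itô's formula to $\zeta_z\sigma_t(\Pi Y)$ in one step. Its drift is $O(1/N)$ in $L^2$, by (3.3) and confinement. Its quadratic variation is $O(1/N)$, by the last assertion of Lemma 2.2.

So along the whole composition the saddle point stays within $C_nN^{-1/2}$ of $\sigma$, locally in $L^2(\Omega;H^{-1/2})$. By the resolvent identity and (3.3), the drift of $\mathbf X$ equals the linear drift above up to $C_nN^{-1/2}$ in $L^2$. The maps $\Pi$ cause exponentially small errors. Gronwall's lemma proves the first claim.

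Both $\mathbf X$ and $\mathbf X^0$ have second derivatives in $u$ bounded by $C_n$ in $L^2$. By (A.3), their first derivatives also differ by $o(1)$. These derivatives are bounded in every $L^p$, and that of $\mathbf X^0$ is Gaussian. So it remains to bound the latter in $L^2$.

Let $\rho_s\in[\epsilon,1]$ be the side of a block at time $s$. Since $K_s\ge K$, Proposition 2.1 and the Poincaré inequality give $G_s^{-1}\ge c(\rho_s^{-2}-\Delta)$. As $\sigma$ maps $H^1$ to $L^2$, it follows that $\|(\rho_s^{-2}-\Delta)G_s\|\le C$.

The process $m_s=G_sh_s$ satisfies $dm_s=G_s(\dot K_s/N)^{1/2}dW_s$. Its derivative in $u$ is therefore
$$m_s'=m'-\int_0^sG_{s'}\sigma'G_{s'}(\dot K_{s'}/N)^{1/2}dW_{s'}.$$
Let $\mathsf b$ be $\rho_s^{-5/2}$ times the indicator of a block at time $s$. We have $\dot K_{s'}\le CG_{s'}^{-1}$, and $\sigma':L^2\to H^{-1}$ is bounded by Lemma 2.3. Hence
$$\|\dot K_{s'}^{1/2}G_{s'}\sigma'G_{s'}\mathsf b\|^2\le C\|G_{s'}\mathsf b\|^2\le C\|(\rho_{s'}^{-2}-\Delta)^{-1}\mathsf b\|^2\le C\rho_s\rho_{s'}.$$
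As $m'$ is bounded, $\mathbb E|\langle\mathsf b,m_s'\rangle|^2\le C\rho_s$. A contribution to the drift at time $s$ is multiplied by $(\epsilon/\rho_s)^{5/2}$ when read at level $r$. Summing over levels gives $\sum_\rho(\epsilon/\rho)^{5/2}\rho^{1/2}\le C\epsilon^{1/2}$. ∎

### 4.2. Energy densities

Let $\|\varphi\|_w=\operatorname{osc}(\varphi)/|\mathbb T|$, with the oscillation taken over $\mathbb B(a)$.

**Lemma 4.3.** *There are $c_1,c_2,c_3$ as in Proposition 4.1 such that, for every $n$, the two differences there have $\|\cdot\|_w$ at most $C\epsilon^{1/4}+o(1)$ times $\|e\|_{16}$ and $\|j\cdot o\|_{16}$ respectively.*

*Proof.* Normalize these norms to $1$, and extend $e,o$ by composing with $\Pi$. By Lemma 4.2 we may replace $\mathbf X$ by $\mathbf X^0$, and by continuity we may take $\tau=0$. All errors below are per unit volume of $\mathbb T$, and "const" means independent of $u$.

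**Step 1** (Gram matrices). Let $\hat Q=\Sigma+\mu\otimes\mu$. We claim that
$$\mathbb Ee(\mathbf X^0)=\Gamma_{\hat Q}(e)+o(1).$$
Indeed, cut the fine lattice into boxes of side $D$. Up to $O(\epsilon^{-3}/D)$ in expectation, $e$ is a sum of $O(N)$-invariant Lipschitz functions of single boxes. In each box, both Gaussian fields have Gram matrix $\hat Q+O(N^{-1/2})$. So they agree up to a rotation and an error $O_D(N^{-1/4})$. Let $N\to\infty$ and then $D\to\infty$.

Write $X(x)$ for the coarse block containing $x$. Expanding (4.1) gives
$$\hat Q_{xy}=\kappa\delta_{xy}+\kappa^2(\mathsf BQ\mathsf B^*)_{xy}+\kappa\epsilon^3(\mathsf q_{xy}+\mathsf q_{yx})+O(\epsilon^5), \tag{4.2}$$
where $\mathsf q_{xy}$ is the average over the fine block $y$ of $u_{X(x)}\cdot m-\kappa Qb_{X(x)}$. It is bounded by Lemma 2.3, and $\epsilon^3\sum_y\mathsf q_{yy}=\mathcal D\mathcal F$.

**Step 2** (The quadratic remainder). Let $Q^0=(s^2-\Delta)^{-1}+\theta$. Here $s$ is a large constant divided by the side of $\mathbb T$, and the constant $\theta\ge0$ makes the diagonal equal to $R\beta_*$. This kernel is the same at all levels, up to the change of units. We claim that
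$$\int|(Q-Q^0)(x,x+y)|^2dx\le C|y|^{3/2}|\mathbb T|. \tag{4.3}$$

Since $Q-Q^0$ vanishes on the diagonal, its value at $(x,x+y)$ is $-\frac12$ times its quadratic form at $\delta_x-\delta_{x+y}$. Write $Q=G_1-G_1UG+m\otimes m$, with $U=\sigma+K-1$.

- The form of $G_1-Q^0$ is $O(\min(|y|,1))$.
- The term $m\otimes m$ contributes $\int|\partial_ym|^4\le C\min(|y|^4,1)|\mathbb T|$.
- We have $G_1UG=G_1^{5/8}YG_1^{1/2}$ with $\|Y\|^2_{\rm HS}\le C|\mathbb T|$, by (A.1) and Lemma 2.3. Apply (A.2) to the symbols $(e^{ipy}-1)(1+\omega)^{-5/8}$ and $(e^{ipy}-1)(1+\omega)^{-1/2}$. The squares of their $L^4$ norms are $O(|y|)$ and $O(|y|^{1/2})$.

This proves (4.3). With $\Sigma^0=\kappa+\kappa^2\mathsf BQ^0\mathsf B^*$, it follows that
$$\sum_x|(\hat Q-\Sigma^0)_{x,x+y}|^2\le C\epsilon^{1/2}(1+|y|)^{3/2}|\mathbb T|. \tag{4.4}$$
Put $\mathcal J_{xy}=N^{-1}\Gamma_{\Sigma^0}(\operatorname{tr}\nabla_x\nabla_ye)$, which does not depend on $n$. Gaussian interpolation to second order gives
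$$\Gamma_{\hat Q}(e)=\text{const}+\tfrac12\operatorname{tr}\mathcal J\hat Q+O(\epsilon^{1/2}).$$

By symmetry, all rows of $\mathcal J$ have the same sum $\hat{\mathcal J}$. If $X(x)=X(y)$, then $\mathsf q_{xy}=\mathsf q_{yy}$. So the $\mathsf q$ terms in (4.2) contribute $\kappa\hat{\mathcal J}\mathcal D\mathcal F+O(\epsilon)$. Since the diagonal of $Q$ is constant, it remains to study $\operatorname{tr}\mathcal AQ$, where $\mathcal A=\mathsf B^*\mathcal J\mathsf B-\epsilon^{-2}\hat{\mathcal J}$.

**Step 3** (Averaging). The operator $\mathcal A$ is $2\epsilon$-periodic and annihilates constants. Its off-diagonal kernel is $O(\epsilon^{-5}e^{-\alpha|x-y|/\epsilon})$. Hence $\pm\mathcal A\le C(-\Delta)(1-\epsilon^2\Delta)^{-1}$, so that
$$\|G_1^{1/2}\mathcal AG_1^{1/2}\|\le C,\qquad\|G_1^{1/2}\mathcal AG_1^{1/2}\|_{\rm HS}\le C\epsilon^{-3/2}|\mathbb T|^{1/2}.$$
Consider the periodic function $y\mapsto\operatorname{tr}(\mathcal AT_yQT_y^*)$. Comparing its maximum and minimum shows that its oscillation is bounded by its second differences with steps $|y|\le4\epsilon$.

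The part $m\otimes m$ contributes $O(\epsilon)$ to these differences, by Lemma 2.3(b). For the part $G$, use
$$\delta_y^2G=-G(\partial_y^2\sigma+\delta_y^2K)G+\text{terms quadratic in }\delta_{\pm y}H.$$
By Lemma 2.3(b), the $\sigma$ term contributes $O(\epsilon^{-3/2}\epsilon^{7/4})$. The $K$ term contributes $O(\epsilon)$, using the trace norm, and the quadratic terms contribute $O(\epsilon^2)$. So, up to $O(\epsilon^{1/4})$, we may replace $\mathcal A$ by its average $\bar{\mathcal A}$ over all translations.

**Step 4** (The equation of motion). The kernel of $\bar{\mathcal A}$ has cubic symmetry. Therefore $\bar{\mathcal A}=\mathsf L(-\Delta)$, where the symbol of $\mathsf L$ satisfies
$$\mathsf L(p)=\mathsf l+O(\epsilon^2|p|^2),\qquad|\mathsf L(p)|\le C(1+\epsilon|p|)^{-2},$$
with $\mathsf l=\mathsf L(0)$ independent of $n$. From $HQ=1+u\otimes m$,
$$\operatorname{tr}\bar{\mathcal A}Q=\text{const}+\langle u,\mathsf Lm\rangle-\operatorname{tr}\mathsf LKQ-\operatorname{tr}\mathsf L\sigma Q.$$
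Put $\mathsf L'=\mathsf L-\mathsf l$, which maps $H^2$ to $L^2$ with norm $O(\epsilon^2)$. By Lemma 2.3(a), the two middle terms give $\mathsf l\,\mathcal D\mathcal F+O(\epsilon^2)$. For the last term,
$$\operatorname{tr}\mathsf L\sigma Q=\big(\mathsf lR\beta_*+(G_1\mathsf L')(0,0)\big)\int\sigma-\operatorname{tr}(\mathsf L'\sigma GUG_1)+\langle\sigma m,\mathsf L'm\rangle.$$
The final term is $O(\epsilon^2)$. By (A.2), the trace is bounded per unit volume by $C\|\mathsf L'(1+\omega)^{-1/2}\|_{L^4}\le C\epsilon^{1/4}$. Up to $O(\epsilon)$, the coefficient of $\int\sigma$ is
$$\mathsf lR\beta_*+|\mathbb T|^{-1}\sum_{p\ne0}\frac{\mathsf L'(p)}{\omega(p)}=|\mathbb T|^{-1}\sum_{p\ne0}\frac{\mathsf L(p)}{\omega(p)}+O(R/L).$$
By scaling, this is $M$ times a number independent of $n$, and the bound on $\mathsf L$ shows that this number is bounded. Since $\int\sigma=2\partial_\tau\mathcal F$, the first claim follows.

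**Step 5** (Vector insertions). By $O(N)$ covariance, $o_x$ has mean zero under a centred law $\Gamma_\Sigma$, and the mean of $\nabla_yo_x$ is a multiple of the identity. Call this multiple $\mathcal J'_{xy}$ when $\Sigma=\Sigma^0$. We have $|\mu|\le C\epsilon^{1/2}$. Taylor expansion in $\mu$ and Gaussian interpolation, with (4.4), give
$$\epsilon^{5/2}\sum_x\Big|\mathbb Eo_x(\mathbf X^0)-\sum_y\mathcal J'_{xy}\mu_y\Big|\le C\epsilon^{1/2}|\mathbb T|.$$
All columns of $\mathcal J'$ have the same sum $\hat{\mathcal J}'$. The sum of $\epsilon^{5/2}\mu_y$ over a coarse block $X$ is $\kappa\nabla_X\mathcal F+O(\epsilon^2)$, and pairs $x,y$ in different coarse blocks contribute $O(\epsilon)$. The second claim follows with $c_3=\kappa\hat{\mathcal J}'$. ∎

### 4.3. Proof of Proposition 4.1

We first show that for every $\delta>0$,
$$\|\varphi\|_{k-1,\alpha/2}\le\delta\|\varphi\|_k+C_\delta\|\varphi\|_w. \tag{4.5}$$
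Let $\|\varphi\|_k=1$, and take two configurations that differ in one cell. Repeat their restrictions to a box of dyadic side $D$, centred near that cell, periodically, and change the copies of the cell one at a time. This shows that the two values of $\varphi$ differ by at most $D^3\|\varphi\|_w+Ce^{-cD}$. If the torus has side less than $D$, this bound is immediate. By (A.3), all entries of order less than $k$ tend to zero uniformly with $\|\varphi\|_w$. They also decay at rate $\alpha$, and (4.5) follows.

Next let $\mathsf J(y,x)$ be the supremum of the $L^{17}$ norms in Lemma 4.2, and $d=|y/M-x|$. Multiplying the Jacobian bounds of all steps gives $\mathsf J\le M^{C_1}e^{-\alpha_0d}$, with $C_1$ independent of $\alpha$. Take a weighted geometric mean of this bound and Lemma 4.2. If $\alpha$ is small enough, we get
$$\mathsf J(y,x)\le CM^{-1/4}e^{-2\alpha d}$$
for large $N$. The Jacobian of $j$ obeys the same bound.

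Apply the chain rule to $\mathbb E\varphi(\Pi\mathbf X)$. The term with $k$ derivatives of $\varphi\circ\Pi$ contains $k$ Jacobians. One of them is summed over the fine index, which costs $M^3$, and the others are summed over the coarse index. By Hölder's inequality this term is at most $CM^{3-k/4}\|\varphi\|_k$. All other terms are at most $C_M\|\varphi\|_{k-1,\alpha/2}$. As $k\ge16$, (4.5) gives a fixed $n_1$ with
$$\|\mathcal T_{n_1}\varphi\|_k\le\tfrac12\|\varphi\|_k+C\|\varphi\|_w. \tag{4.6}$$

Put $\hat e=e-c_1(e)\partial_\tau\mathcal F-c_2(e)\mathcal D\mathcal F$ at level $r$. By Proposition 3.4(c), $\mathcal T_i\hat e$ equals the first difference in Proposition 4.1 for $i$ levels, up to $o(1)\|e\|_k$. So Lemma 4.3 gives $\|\mathcal T_i\hat e\|_w\le(C2^{-i/4}+o(1))\|e\|_k$. Iterating (4.6) up to a large multiple $n$ of $n_1$ proves the first bound. The second follows in the same way from $j\cdot(o-c_3(o)\nabla\mathcal F)$. ∎

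## 5. The flow and the two-point function

### 5.1. The flow

Let $\bar\Phi_x=R^{-5/2}\sum_{y\in x}\Phi_y$ be the block spin at level $R$. Let $O_x$ be its conditional expectation given the current variable. Then $j\cdot O$ evolves by $D\Psi$, and so does $\dot f=\partial_\beta f$.

We apply the second kernel to $f^{\rm in}$ and run through level $1$. By Lemma 3.1 and Proposition 3.4, at level $R_0=2$ we have, with $\tau_0=2(\beta-\beta_*)$,
$$f=\mathcal F+O(1/N),\qquad\dot f=2\partial_\tau\mathcal F+O(1/N),\qquad O=\nabla\mathcal F+O(1/N). \tag{5.1}$$

A *cycle* consists of $n$ ordinary levels and one modified level. In the modified level we replace $\frac14\mathsf P$ by $\frac1{4z^2}\mathsf P$, and multiply $u$ by an extra factor $z$ at the end. The covariance thus returns to $\kappa I$. Section 3 applies unchanged for $z$ near $1$. From now on $M=2^{n+1}$ and $R_i=2M^i$.

**Proposition 5.1.** *There are constants $n,B,B',\bar\tau$ such that the following holds for large $N$, as long as $L/R_i$ is large. There are nested intervals $I_i$, and cycles whose kernels are the same for all $\beta\in I_i$. For $\beta\in I_{i-1}$ (or $\beta\in I_0$, if $i=0$), at level $R_i$,*
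$$f=\mathcal F(\cdot,\kappa I,\tau_i)+e_i,\qquad O=Z_i(\nabla\mathcal F+o_i),$$
$$\|e_i\|_{17}\le B/N,\qquad\|\dot e_i\|_{16}\le B'\dot\tau_i/N,\qquad\|j\cdot o_i\|_{16}\le B'/N.$$
*The function $\tau_i$ maps $I_i$ increasingly onto $[-\bar\tau,\bar\tau]$, and*
$$\tau_{i+1}=M\tau_i+O(1/N),\qquad\dot\tau_i=R_i^{1+O(1/N)},\qquad Z_i=R_i^{O(1/N)}.$$

*Proof.* The case $i=0$ is (5.1). Suppose the statement holds for $i$. Let $\beta_i$ be the zero of $\tau_i$, and set
$$z=1+c_2(e_i(\beta_i)),\qquad\tau_{i+1}=M(\tau_i+c_1(e_i)),\qquad Z_{i+1}=Z_i(1+c_3(o_i)).$$
Below, $C$ does not depend on $n$. We take $\bar\tau$ so small that Proposition 4.1 applies and all data in the cycle are admissible.

Apply Propositions 3.4 and 4.1 to the first $n$ levels, and Proposition 3.4 to the last one. The new state is
$$\mathcal F(u/z,\kappa z^{-2}I,M\tau_i)+Mc_1(e_i)\partial_\tau\mathcal F+c_2(e_i)\mathcal D\mathcal F+O\big((C\delta B+C_n)/N\big).$$
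Expand the first term in $z-1$. The remaining coefficient of $\mathcal D\mathcal F$ is $c_2(e_i(\beta))-c_2(e_i(\beta_i))$, which is $O(B'\bar\tau/N)$ by the bound on $\dot e_i$. Hence
$$\|e_{i+1}\|_{17}\le(C\delta B+C_n+CB'\bar\tau)/N.$$
Apply the same propositions to $\dot f=\dot\tau_i\partial_\tau\mathcal F+\dot e_i$ and to $j\cdot O$. We get
$$\dot\tau_{i+1}=M\dot\tau_i(1+O(B'/N)),$$
$$\|\dot e_{i+1}\|_{16}\le C\|\dot e_i\|_{16}+C_{n,B}\dot\tau_i/N,\qquad\|j\cdot o_{i+1}\|_{16}\le C\delta\|j\cdot o_i\|_{16}+C_{n,B}/N.$$
Choose $\delta$ small, $n$ large, $B$ large, $B'$ large and $\bar\tau$ small, in this order. The induction then closes, with $I_{i+1}=\{\beta\in I_i:|\tau_{i+1}|\le\bar\tau\}$. ∎

Let $\beta_c(L)$ be the zero of the last $\tau_i$. At this point $|\tau_i|\le|\tau_{i+1}|/M+C/N$ for all earlier $i$, so all $\tau_i$ are $O(1/N)$. In particular $\beta_c(L)=\beta_*+O(1/N)$.

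Let $1/10\le\beta<\beta_c(L)$, with $\beta_c(L)-\beta$ bounded below, and let $L$ be large. Let $i$ be the first index with $\beta\notin I_i$. If $i\ge1$, then $-2M\bar\tau\le\tau_i<-\bar\tau$. The bound on $\dot\tau_i$ gives, in all cases,
$$cR_i^{-1-C/N}\le\beta_c(L)-\beta\le CR_i^{-1+C/N}. \tag{5.2}$$
We continue with ordinary levels, doubling $\tau$ each time, until $\tau\le-\tau_*/2$. This takes a bounded number of levels, so the errors remain $O(1/N)$. We call the resulting level the *exit level*. It is comparable to $R_i$. In the last application of the second kernel we use the margin $\varrho=a/2$.

### 5.2. Block spin correlations

**Lemma 5.2.** *At each level $R=R_i$ that is reached, and at the exit level,*
$$cR^{-C/N}\le\mathbb E|\bar\Phi_x|^2\le CR^{C/N}.$$
*At the exit level, also $\mathbb E\,\bar\Phi_x\cdot\bar\Phi_y\le CR^{C/N}e^{-c|x-y|}$.*

*Proof.* Use the law of total covariance along the Markov chain. By Lemmas 3.2(b) and 3.3, each step at level $r$ contributes at most $Cr^{C/N}e^{-c|x'-y'|}$ for blocks $x',y'$ of that level. The factor $1/N$ in Lemma 3.2(b) cancels the sum over components. The initial step contributes only on the diagonal. Summing over blocks multiplies these bounds by $C(r/R)^2$. Hence
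$$|\mathbb E\,\bar\Phi_x\cdot\bar\Phi_y-\mathbb E\,O_x\cdot O_y|\le CR^{C/N}e^{-c|x-y|}.$$
Since $|O_x|\le CR^{C/N}$, the upper bound follows.

For the lower bound, integrate by parts under $e^{N\tilde f}\Gamma_{\kappa I}$:
$$\mathbb E\,\tfrac1N\operatorname{div}_xO_x=\mathbb E\,O_x\cdot(\kappa^{-1}u_x-\nabla_x\tilde f)\le C(\mathbb E|O_x|^2)^{1/2}.$$
The map $\Pi$ is the identity on the cell of $x$, except with exponentially small probability, as in Lemma 3.3. By (2.6), the left side is therefore $Z(\mathbb E\langle b_x,Gb_x\rangle+O(1/N))$, where $Z=R^{O(1/N)}$ is the current normalization. This is at least $cZ$ by Proposition 2.1. Finally, $\mathbb E|\bar\Phi_x|^2\ge\mathbb E|O_x|^2$.

At the exit level $\tau^-\ge\tau_*/2$, so the bounds of Proposition 2.1 and Lemma 2.2 do not depend on $\kappa$. If $\tau<-\tau_*$, the exit level is $2$, and we use type (II) with $t=1$ and $|h|\le1$. With the margin $a/2$ we get $\|\tilde f\|_{2,\alpha}\le C_0$. As $\kappa$ is small, Lemma 3.2 applies to the whole remaining measure, with $A=\kappa I$ and $u'=0$. By symmetry $\mathbb EO_x=0$, so Lemma 3.2(b) gives $|\mathbb E\,O_x\cdot O_y|\le CR^{C/N}e^{-c|x-y|}$. ∎

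Since $S_{\beta,L}\ge0$, the lemma has two consequences. At every level it covers,
$$\sum_{|x|\le2R}S_{\beta,L}(x)\ge cR^{2-C/N},\qquad\sum_{|x|\le R/2}S_{\beta,L}(x)\le CR^{2+C/N}. \tag{5.3}$$
At the exit level,
$$\sum_xS_{\beta,L}(x)\le CR^{2+C/N},\qquad S_{\beta,L}(x)\le CR^6e^{-c|x|/R}. \tag{5.4}$$

### 5.3. Proofs of the theorems

Put $\hat\beta=\liminf_L\beta_c(L)$, and fix a sequence $\mathcal L$ of side lengths along which $\beta_c(L)\to\hat\beta$. Then $\hat\beta=\beta_*+O(1/N)$.

*Proof of Theorem 1.2.* Fix $i$. For large $L\in\mathcal L$ we have $\hat\beta\in I_i$. So (5.3) gives the lower bound on $\chi_R(\hat\beta)$, first at the scales $R_i$ and then for all $R$ by monotonicity.

For arbitrary large $L$ we have $\hat\beta\le\beta_c(L)+o(1)$. So either $\hat\beta\in I_i$, or the flow has left the intervals earlier, on the side of negative $\tau$. In the first case (5.3) gives the upper bound, and in the second (5.4) does.

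In particular $\chi(\hat\beta)=\infty$. On the other hand, (5.2) and (5.4) show that $\chi(\beta)$ and $\xi(\beta)$ are finite for $1/10\le\beta<\hat\beta$. For $\beta<1/10$ they are finite by the mean-field bound of [BFS], which gives uniform exponential decay for $\beta<1/6$. Thus $\hat\beta=\beta_c$.

Finally, $R^{-3}\chi_R(\beta_c)\to0$, which excludes long-range order. ∎

*Proof of Theorem 1.1.* It remains to prove the power laws. Let $\beta=\beta_c-t$. By (5.2), the exit level is at most $Ct^{-1-C/N}$ for all large $L$. So (5.4) gives both upper bounds. Along $\mathcal L$ the exit level is at least $ct^{-1+C/N}$, and (5.3) gives the lower bound on $\chi$.

Let $S$ be a limit of $S_{\beta,L}$ along a subsequence of $\mathcal L$. By reflection positivity, its sums over the planes $x_1=l$ have the form $\int\lambda^{|l|}\rho(d\lambda)$, where $\rho$ is a positive measure on $[0,e^{-1/\xi}]$. The infrared bound [FSS] states that $\hat S(p)\le1/\omega(p)$. At $p=(\pi,0,0)$ it gives $\int\frac{1-\lambda}{1+\lambda}\,d\rho\le\frac14$. Therefore
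$$ct^{-2+C/N}\le\sum_xS(x)=\int\frac{1+\lambda}{1-\lambda}\,d\rho\le C(1+\xi)^2.$$
For small $t$ this is the lower bound on $\xi$. ∎

## Appendix A. Standard tools

**A.1. Sobolev estimates.** The embeddings $H^{1/2}\subset L^3$, $H^1\subset L^6$, $H^2\subset L^\infty$ and the product bound $H^1\cdot H^1\subset H^{1/2}$ hold uniformly in the mesh. For Fourier multipliers $F_1,F_2$,
$$\|F_1\rho F_2\|^2_{\rm HS}=\int|\hat\rho|^2\,\big(|F_1|^2*|F_2|^2\big).$$
Evaluating the convolutions in three dimensions gives
$$\|G_1^{1/2}\rho G_1^{1/2}\|_{\rm HS}\asymp\|\rho\|_{H^{-1/2}},\quad\|G_1^{1/4}\rho G_1\|_{\rm HS}\le C\|\rho\|_{H^{-1/2}},\quad\|G_1^{3/8}\rho G_1^{1/2}\|_{\rm HS}\le C\|\rho\|_{L^2}. \tag{A.1}$$
By a partition of unity, $\|G_1^{1/2}\rho G_1^{1/2}\|\le C\|\rho\|_{H^{-1/2}_{\rm ul}}$. Cauchy–Schwarz and duality give
$$\|F_1\rho F_2\|_{\rm HS}\le\|\rho\|_{L^2}\|F_1\|_{L^4}\|F_2\|_{L^4},\qquad\|\operatorname{diag}(F_1YF_2)\|_{L^2}\le\|Y\|_{\rm HS}\|F_1\|_{L^4}\|F_2\|_{L^4}. \tag{A.2}$$

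**A.2. Quasi-local forms.** Consider a multilinear form on the spaces $H^s$, $|s|\le1$. It is *quasi-local* if, for arguments supported in balls of bounded radius, it is at most $Ce^{-c\operatorname{diam}}$ times the product of their norms. Here diam is the diameter of the set of centres, together with any block indices of the form. Inserting a partition of unity shows that contractions of quasi-local forms are quasi-local.

The inverse of a coercive quasi-local operator $T:H^s\to H^{-s}$ is quasi-local, by the Combes–Thomas argument. Indeed, if $|\nabla\phi|\le\delta$, Schur's test gives $\|e^\phi Te^{-\phi}-T\|\le C\delta$, so the conjugated operator is invertible for small $\delta$.

**A.3. Interpolation.** Let $\psi$ be a Banach-valued function on a product of boundedly many balls, with radii bounded below. The Landau–Kolmogorov inequality states that
$$\sup|D^i\psi|\le C\,(\sup|\psi|)^{1-i/l}\,\|\psi\|_{C^l}^{i/l},\qquad0\le i\le l. \tag{A.3}$$
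The constant does not depend on the dimension, since one can restrict to the span of the base point and the directions.

**A.4. Dobrushin's criterion.** Consider finitely many cells with metric state spaces. Suppose the conditional law of cell $B$ is $\mathsf C_{BB'}$-Lipschitz in the state of $B'$, for the Wasserstein distance $W_1$. Suppose the row and column sums of $e^{\alpha|B-B'|}\mathsf C_{BB'}$ are at most $1/2$. Suppose also that two independent samples of any one-cell conditional law have mean squared distance at most $v$. Then [Fö]
$$|\operatorname{Cov}(F,F')|\le Cv\sum_{B,B'}e^{-\alpha|B-B'|}\operatorname{Lip}_B(F)\operatorname{Lip}_{B'}(F'). \tag{A.4}$$
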